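# Lusztig restriction of regular unipotent classes and Gelfand–Graev modules for all $p$ and $q$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonnafé computed the Lusztig restriction of the characteristic function of a regular unipotent class of a finite reductive group, for $p$ good and $q$ large. We remove both hypotheses and replace his case-by-case answer by a uniform formula involving Tits lifts. We then prove that the Deligne–Lusztig restriction of an integral Gelfand–Graev module to any Levi subgroup is an explicit Gelfand–Graev module placed in one degree, as conjectured by Bonnafé and Rouquier. Along the way we remove the hypothesis on $q$ from Lusztig's theorem comparing Lusztig induction with induction of character sheaves.

## 1. Introduction

### 1.1. The problem and known results

Let $G$ be a connected reductive group over $k=\overline{\mathbb F}_p$, and let $F$ be the Frobenius endomorphism of an $\mathbb F_q$-structure. As in [B], Suzuki and Ree groups are not considered. Let $P=LV$ be a parabolic subgroup with unipotent radical $V$ and $F$-stable Levi subgroup $L$. The variety
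$$Y=\{xV\in G/V : x^{-1}F(x)\in V\,F(V)\}$$
is smooth of pure dimension $d=\dim V-\dim (V\cap F(V))$. For $g\in G^F$ and $l\in L^F$, let $\mathscr L(g,l)\in\mathbb Z$ be the Lefschetz number of $y\mapsto gyl^{-1}$ on $H_c^*(Y,\overline{\mathbb Q}_\ell)$, where $\ell\ne p$. Lusztig induction and restriction are
$$R_L^Gf(g)=\frac1{|L^F|}\sum_l\mathscr L(g,l)f(l),\qquad {}^*\!R_L^Gf(l)=\frac1{|G^F|}\sum_g\mathscr L(g,l)f(g).$$
Let $\gamma_g$ be the function equal to $|C_G(g)^F|$ on the $G^F$-class of $g$ and to $0$ elsewhere, and use the same notation in $L^F$. Then ${}^*\!R_L^G\gamma_g=\mathscr L(g,\cdot)$ and $R_L^G\gamma_l=\mathscr L(\cdot,l)$. If $g$ is unipotent and $l$ is not, then $\mathscr L(g,l)=0$.

The best previous results known to me are the following.

**Regular unipotent classes.** Let $u\in G^F$ be regular unipotent. For $p$ good and $q$ large, Digne, Lehrer and Michel [DLM2] proved that ${}^*\!R_L^G\gamma_u=\gamma_v$ for some regular unipotent $v\in L^F$. Under the same hypotheses, the main theorem of Bonnafé [B, §15] identifies $v$, using a table computed case by case. The case $F(P)=P$ is in [DLM1].

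**Gelfand–Graev characters.** The Lusztig restriction of a Gelfand–Graev character is conjectured to be $(-1)^d$ times a Gelfand–Graev character. This was known if $F(P)=P$, if $Z(L)$ is connected, or if $p$ is almost good and $q$ is large. See [DLM1, DLM2] and [BK, Theorem 2.3].

**Gelfand–Graev modules.** Bonnafé and Rouquier [BR, Conjecture 2.3] conjectured the corresponding statement in the derived category, with integral coefficients. It was known if $F(P)=P$, and if $L$ is a torus. The torus case is due to Dudas [Du], after the Coxeter case in [BR]. Eteve [Et] gave another proof.

**Character sheaves.** The hypothesis on $q$ comes from a theorem of Lusztig [L3], recalled in §2. Shoji removed it when $Z(G)$ is connected. Cotner [Co] recently proved the Mackey formula in general by base change. Geck [Ge] records the removal of the hypothesis from Lusztig's theorem as an open problem and proposes a conjecture that would imply it.

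### 1.2. Notation

Fix an $F$-stable pinning $(T,B,(x_\alpha)_{\alpha\in\Delta})$ of $G$, so that $F(x_\alpha(a))=x_{\sigma\alpha}(a^q)$ for a permutation $\sigma$ of $\Delta$. Let $\Phi$ be the root system, $W$ the Weyl group and $U$ the unipotent radical of $B$. Write $u_\alpha$ ($\alpha\in\Delta$) for the simple coordinates of $u\in U$, and put
$$\mathcal U=\{u\in U: u_\alpha=1\text{ for all }\alpha\in\Delta\}.$$
The elements of $\mathcal U$ are regular, so their centralizers in $U$ have dimension $|\Delta|$. Since $U$-classes are closed, $\mathcal U$ is a single $U$-class. Every regular unipotent element of $G^F$ lies in $\mathcal U^F$ for a suitable $F$-stable pinning.

For $I\subset\Delta$, let $P_I=L_IV_I$ be the standard parabolic subgroup, $\pi_I:P_I\to L_I$ the projection, and $U_I=U\cap L_I$. The pinning gives homomorphisms $\phi_\alpha:\mathrm{SL}_2\to G$. Put $\dot s_\alpha=\phi_\alpha\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The *Tits lift* $\dot w$ of $w\in W$ is the product of the $\dot s_\alpha$ along any reduced expression. If $\alpha$ and $w\alpha$ are simple, then ${}^{\dot w}x_\alpha(a)=x_{w\alpha}(a)$ [Sp, §9.3].

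Choose a partition $\Delta=\Delta_0\sqcup\Delta_1$ into two sets of mutually orthogonal roots, and put $\Delta_n=\Delta_{n\bmod 2}$. Set
$$u_{I,n}=\prod_{\alpha\in I\cap\Delta_n}x_\alpha(1),\qquad u_\circ=u_{\Delta,0}\,u_{\Delta,1}\in\mathcal U .$$

Suppose that $w(J)=I$ with $I,J\subset\Delta$. Let $N(w)=\Phi^+\cap w\Phi^-$, and let $I_1,I_2,\dots$ be the connected components of $I$. For $\alpha\in I_i$ put
$$c_i=\tfrac12\sum_{\beta\in N(w)}\langle\alpha,\beta^\vee\rangle\langle\beta,\alpha^\vee\rangle .$$
This is a non-negative integer independent of $\alpha$ (Lemma 4.1). Given $u\in\mathcal U$, choose $x\in U$ with $u=xu_\circ x^{-1}$ and define
$$\kappa_w=\prod_i u_{I_i,0}\,u_{I_i,1}\cdots u_{I_i,c_i-1},\qquad \tilde w=\pi_I(x)\,\kappa_w\,\dot w\,\pi_J(x)^{-1}\in U_I\dot w. \tag{1}$$

### 1.3. New results

There is no condition on $p$, $q$ or $Z(G)$ in any of the statements below.

**Theorem A.** *Let $u\in\mathcal U^F$, $I\subset\Delta$, $J=\sigma I$, and let $w\in W$ satisfy $w(J)=I$. Choose $g\in G$ with $g^{-1}F(g)=\tilde w$. Then $L={}^gL_I$ and $v={}^g\pi_I(u)$ are $F$-stable, and*
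$${}^*\!R_L^G\gamma_u=\gamma_v .$$

By Lang's theorem, every $F$-stable Levi subgroup $L$ arises in this way. We may also write $L={}^gL_I$ with $g^{-1}F(g)=\dot w$. Then $({}^gx_\alpha)_{\alpha\in I}$ is an $F$-stable pinning of $L$, which we call an *induced pinning*. Let $U_L$ and $\mathcal U_L$ be the associated analogues of $U$ and $\mathcal U$.

Since $\tilde w\in U_I\dot w$, Theorem A shows that $v$ can be taken in $\mathcal U_L^F$. If $p$ is good for $L$, this already determines the class of $v$. In bad characteristic the factor $\kappa_w$ matters (§4.4).

Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_\ell$. Fix a non-trivial character $\psi_0:\mathbb F_q\to\mathcal O^\times$, and put
$$\psi(u)=\psi_0\Big(\sum_{\alpha\in\Delta}u_\alpha\Big),\qquad e_\psi=\frac1{|U^F|}\sum_{u\in U^F}\psi(u)^{-1}u .$$
The Gelfand–Graev module $\mathcal OG^Fe_\psi$ has character $\Gamma_\psi=\mathrm{Ind}_{U^F}^{G^F}\psi$. All Gelfand–Graev modules are obtained by varying the pinning. Let $\psi_L$ be the character of $U_L^F$ attached to $\psi_0$ and an induced pinning.

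**Theorem B.** *For every $P$ and every $\ell\neq p$, there is an isomorphism*
$$e_\psi\,R\Gamma_c(Y,\mathcal O)\simeq e_{\psi_L}\mathcal OL^F[-d]$$
*in the derived category of right $\mathcal OL^F$-modules. In particular ${}^*\!R_L^G\Gamma_\psi=(-1)^d\,\Gamma_{\psi_L}$.*

Taking $\mathcal O$-duals shows that $R\mathrm{Hom}_{\mathcal OG^F}(R\Gamma_c(Y,\mathcal O),\mathcal OG^Fe_\psi)$ is $\mathcal OL^Fe_{\psi_L}$ shifted by $d$. This is the Bonnafé–Rouquier conjecture for Frobenius endomorphisms.

**Corollary.** *(a) For every $\mathcal OL^F$-module $M$,*
$$e_\psi\big(R\Gamma_c(Y,\mathcal O)\otimes^{\mathbb L}_{\mathcal OL^F}M\big)\simeq e_{\psi_L}M[-d].$$
*(b) The Curtis homomorphism of [BK], between the endomorphism algebras of the Gelfand–Graev representations of $G^F$ and $L^F$, is defined over $\mathcal O$ for all $L$ and all $\ell\ne p$.*

Part (b) is [BK, Conjecture 2(a)], proved there when $L$ is a torus or $\ell\nmid|W|$. See [LS] for the structure of these algebras when $\ell$ is good.

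The proof of Theorem A rests on two results of independent interest. The first extends it from regular classes to all induced unipotent classes.

**Theorem C.** *Let $u\in G^F$ and $v\in L^F$ be unipotent. If $\dim C_G(u)<\dim C_L(v)$, then $\mathscr L(u,v)=0$. If the two dimensions are equal, then*
$$\Xi(u,v)=\{x\in G: x^{-1}ux\in vV\}/C_L^\circ(v)V$$
*is a finite set with a canonical action of $F$ (defined in §3.2, even when $F(V)\neq V$), and*
$$\mathscr L(u,v)=|C_L^\circ(v)^F|\cdot|\Xi(u,v)^F| .$$

For earlier results on the support and values of $\mathscr L$ at unipotent elements, see [DM].

**Theorem D.** *Let $A$ be a cuspidal character sheaf on $L$ with a Weil structure $F^*A\simeq A$. Give $K=\mathrm{ind}_L^GA$ the induced Weil structure. Then the characteristic functions satisfy $\chi_K=R_L^G\chi_A$.*

We use the Mackey formula through two standard consequences: $\mathscr L$ does not depend on $P$, and ${}^*\!R_L^G$ commutes up to sign with Alvis–Curtis duality [GM, §§3.3–3.4]. The Mackey formula is proved in [BM] for $q>2$, and in [Co, Theorem 1.1], using [GRV], for all $q$.

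## 2. Proof of Theorem D

Lusztig [L3, Theorem 1.14 and Proposition 9.2] proved Theorem D for $q\geq q_0$, where $q_0$ depends only on the root datum. His assumption on $p$ served only to ensure the cleanness of cuspidal character sheaves, which holds in all characteristics by [L5]. See [Ge, §3.4].

Passing to extensions of large prime degree is Cotner's idea [Co], building on Digne [Di], and the next lemma is a form of their argument. The congruence for Frobenius traces used after it appears in [Ge, §4]. The additional observation is that no exact identity between the two fields is needed: for fixed $q$, congruences modulo infinitely many primes suffice.

Write $\mathscr L_r$ for the function $\mathscr L$ attached to $F^r$.

**Lemma 2.1.** *Let $r$ be a prime not dividing $p|G^F|$, and let $g\in G^F$. Then $\mathscr L_r(g,F(l))=\mathscr L_r(g,l)$ for $l\in L^{F^r}$, and $\mathscr L_r(g,l)\equiv\mathscr L(g,l)\pmod r$ for $l\in L^F$.*

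*Proof.* Give $G^r$ the Frobenius $\mathbf F(g_1,\dots,g_r)=(Fg_r,Fg_1,\dots,Fg_{r-1})$. The first projection identifies its fixed points with $G^{F^r}$. It also identifies the Deligne–Lusztig variety of $P\times FP\times\dots\times F^{r-1}P$ with that of $(G,P,F^r)$. By independence of the parabolic subgroup, $\mathscr L_r$ can be computed on the variety of $P^r$, which is
$$\mathbf Y=\{(x_iV)_{i\in\mathbb Z/r}: x_i^{-1}F(x_{i-1})\in VF(V)\text{ for all }i\}.$$
The cyclic shift $\tau$ acts on $\mathbf Y$ with fixed locus $Y$, and it acts on $G^{F^r}\times L^{F^r}$ as $F$. This gives the first assertion.

For $l\in L^F$, the automorphism $h:y\mapsto gyl^{-1}$ commutes with $\tau$ and has order prime to $r$. The Lefschetz number of an automorphism of finite order equals that of its $p$-part on the fixed locus of its $p'$-part [DL, Theorem 3.2]. Hence the Lefschetz number of $\tau h$ on $\mathbf Y$ is that of $h$ on $Y$. Finally, the Lefschetz numbers of $\tau h$ and $h$ on $\mathbf Y$ are integers, and they are congruent modulo $r$ because $\tau^r=1$. ∎

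*Proof of Theorem D.* Write $\chi^{(r)}$ for characteristic functions with respect to $F^r$ and the iterated Weil structures. These functions are $F$-invariant. The assertion is unchanged by rescaling the Weil structure of $A$. Since $A$ is clean, we may therefore assume that all Frobenius eigenvalues on its stalks are roots of unity [L2, 25.1].

Suppose that $\delta=\chi_K(g)-R_L^G\chi_A(g)\ne0$ for some $g\in G^F$. Let $R\subset\overline{\mathbb Q}_\ell$ be the ring generated by $\delta^{-1}$, by $|L^F|^{-1}$, and by the Frobenius eigenvalues on the stalk of $K$ at $g$ and on the stalks of $A$ at the points of $L^F$. It is finitely generated, so only finitely many rational primes are invertible in it. Choose a prime $r\nmid p|G^F|$ that is not invertible in $R$ and satisfies $q^r\ge q_0$. Let $\mathfrak m$ be a maximal ideal containing $r$ in the integral closure of $R$ in $\overline{\mathbb Q}_\ell$.

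Lusztig's theorem for $F^r$ gives
$$|L^{F^r}|\,\chi^{(r)}_K(g)=\sum_{l\in L^{F^r}}\mathscr L_r(g,l)\,\chi_A^{(r)}(l).$$
Reduce this modulo $\mathfrak m$. The non-trivial $F$-orbits on $L^{F^r}$ have size $r$, and the summand is constant on them. So $|L^{F^r}|\equiv|L^F|$, and only the elements $l\in L^F$ contribute to the sum. At an $F$-fixed point the eigenvalues for $F^r$ are the $r$-th powers of those for $F$, so $\chi^{(r)}\equiv\chi^r$ there. By Lemma 2.1,
$$|L^F|\,\chi_K(g)^r\equiv\sum_{l\in L^F}\mathscr L(g,l)\,\chi_A(l)^r\pmod{\mathfrak m}.$$
The coefficients are integers, so $(|L^F|\delta)^r\in\mathfrak m$. This is impossible, because $|L^F|\delta$ is a unit. ∎

## 3. Proof of Theorem C

### 3.1. Induction of arbitrary local systems

For a Levi subgroup $M$ of a connected reductive group $H$, put $Z_M=Z(M)^\circ$ and $M_{\rm gen}=\{m\in M: C_H^\circ(m_s)\subset M\}$. For $L\subset G$, conjugation gives an isomorphism [B, Lemma 1.4]
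$$V\times L_{\rm gen}\xrightarrow{\ \sim\ }L_{\rm gen}V,\qquad (y,l)\mapsto yly^{-1}. \tag{2}$$

Let $\mathcal E$ be an $M$-equivariant local system on a unipotent class $C$ of $M$. Let $\Sigma_M^H$ be the union of the $H$-conjugates of $Z_MC\cap M_{\rm gen}$. The map $H\times^M(Z_MC\cap M_{\rm gen})\to\Sigma_M^H$ is finite étale, and $\overline{\mathbb Q}_\ell\boxtimes\mathcal E$ defines a local system on its source. Let $K_M^H(\mathcal E)$ be the unshifted intersection cohomology complex of $\overline{\Sigma_M^H}$ with coefficients in the direct image of this local system. A Weil structure on $\mathcal E$ gives one on $K_M^H(\mathcal E)$. We use three results of Lusztig.

* **(F1)** $K_M^H(\mathcal E)$ is the unshifted parabolic induction of $K_M^M(\mathcal E)$, for any parabolic subgroup with Levi $M$ ([L1, Proposition 4.5], [L4, Proposition 5.7]).
* **(F2)** If $\mathcal E$ is cuspidal, the restriction of $K_M^H(\mathcal E)$ to the unipotent variety $H_{\rm uni}$ is a shift of a semisimple perverse sheaf [L1, Theorem 6.5].
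* **(F3)** As $(M,C,\mathcal E)$ runs over the $F$-stable cuspidal data, the functions $\chi_{K_M^H(\mathcal E)}$ span the class functions on $H^F_{\rm uni}$ ([L2, §§24–25], [L5]).

**Proposition 3.1.** *Let $\mathcal E$ be any equivariant local system with a Weil structure on an $F$-stable unipotent class of $L$. Then $R_L^G\chi_{K_L^L(\mathcal E)}=\chi_{K_L^G(\mathcal E)}$ on $G^F_{\rm uni}$.*

*Proof.* Let $\nabla:L\to\mathfrak c=L/\!/L$ be the adjoint quotient. Then $L_{\rm gen}$ is the preimage of an open set $\mathfrak c_{\rm gen}$. Writing $\bar y$ for the image in $L$ of $y\in P$, consider the proper map
$$\varpi:G\times^PP\to G\times\mathfrak c,\qquad [x,y]\mapsto(xyx^{-1},\nabla(\bar y)).$$
Its image is finite over $G$, and the only point of the image above a unipotent element $u$ is $(u,\nabla(1))$. A shifted equivariant perverse sheaf $A$ on $L$ defines a complex on $G\times^PP$. Let $\mathrm I(A)$ be its direct image under $\varpi$. The direct image of $\mathrm I(A)$ on $G$ is the parabolic induction of $A$.

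By (2), the restriction of $\varpi$ over $G\times\mathfrak c_{\rm gen}$ is $G\times^LL_{\rm gen}\to G\times\mathfrak c_{\rm gen}$, which is defined over $\mathbb F_q$. Say that $A$ *satisfies* $(*)$ if $\mathrm I(A)$ is a shift of a perverse sheaf that is the intermediate extension of its restriction to $G\times\mathfrak c_{\rm gen}$. In that case, a Weil structure on $A$ gives one on this restriction, which extends uniquely to $\mathrm I(A)$. Let $i_A(u)$ be the resulting Frobenius trace at $(u,\nabla(1))$, for $u\in G^F_{\rm uni}$.

*Step 1: for any datum $(M,C',\mathcal E')$ in $L$, the complex $A=K_M^L(\mathcal E')$ satisfies $(*)$. If the datum is $F$-stable, then $i_A=\chi_{K_M^G(\mathcal E')}$ on $G^F_{\rm uni}$.*

The complex $\mathrm I(A)$ is semisimple by the decomposition theorem. By (F1) and transitivity of induction, its direct image on $G$ is $K_M^G(\mathcal E')$. Finite direct image is exact and faithful on perverse sheaves. So all simple summands of $\mathrm I(A)$ occur with the same shift, and their supports map onto $\overline{\Sigma_M^G}$.

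A point of the support of $\mathrm I(A)$ has the form $(g,\nabla(z))$, with $z\in Z_M$ conjugate to $g_s$. If $g\in\Sigma_M^G$, then $C_G^\circ(z)=M$ for dimension reasons, so this point lies in $G\times\mathfrak c_{\rm gen}$. This proves $(*)$. Over $\Sigma_M^G$, the transitivity isomorphism comes from $G\times^L(L\times^M-)=G\times^M-$, which is defined over $\mathbb F_q$. The two Weil structures on $K_M^G(\mathcal E')$ thus agree on $\Sigma_M^G$, hence everywhere.

*Step 2: linearity.* Let $\mathcal S$ be the class of complexes $\overline{\mathbb Q}_\ell\boxtimes A_0$ on $Z_LL_{\rm uni}$, where $A_0$ is a shift of an equivariant semisimple perverse sheaf on $L_{\rm uni}$. Up to a common shift, such a complex is a sum of complexes $A_\iota=K_L^L(\mathcal E_\iota)[\dim C_\iota]$, with $\mathcal E_\iota$ irreducible on a unipotent class $C_\iota$. So it satisfies $(*)$, by Step 1 with $M=L$.

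Fix Weil structures on the $F$-stable $A_\iota$. By triangularity, their characteristic functions form a basis of the class functions on $L^F_{\rm uni}$. Define a linear map $\mathbf i$ on this space by $\mathbf i(\chi_{A_\iota})=i_{A_\iota}$. Then
$$\mathbf i(\chi_A)=i_A\quad\text{for every }A\in\mathcal S\text{ with a Weil structure.}$$
Indeed, Frobenius permutes the isotypic components of $A$ and the corresponding summands of $\mathrm I(A)$. Components that are not stable contribute to neither side. A stable component $A_\iota\otimes E$ contributes to both sides with the same factor $\pm\mathrm{Tr}(F,E)$.

*Step 3: $\mathbf i=R_L^G$.* Let $A=K_M^L(\mathcal E')$ for an $F$-stable cuspidal datum. Let $A'$ be its restriction to $Z_LL_{\rm uni}=\nabla^{-1}(\nabla(Z_L))$, extended by zero. Since $A$ is equivariant under translation by $Z_L$, (F2) shows that $A'\in\mathcal S$.

By proper base change, $\mathrm I(A')$ is the restriction of $\mathrm I(A)$ to $G\times\nabla(Z_L)$. The Weil structures agree over $\mathfrak c_{\rm gen}$, hence everywhere, by $(*)$ for $A'$. So, on unipotent elements,
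$$\mathbf i(\chi_A)=i_{A'}=i_A=\chi_{K_M^G(\mathcal E')}=R_M^G\chi_{K_M^M(\mathcal E')}=R_L^G\chi_A .$$
The last two equalities use Theorem D for $G$ and for $L$, and transitivity of Lusztig induction. By (F3), $\mathbf i=R_L^G$. The proposition follows from Steps 1 and 2 applied to $K_L^L(\mathcal E)$. ∎

### 3.2. Bonnafé's normalization

Let $v\in L$ be unipotent with class $C$. For the moment, $L$ and $v$ need not be $F$-stable. We recall a construction from [B, Proposition 2.5, Theorem 3.3 and Remark 3.4].

Every element of $\overline{\Sigma_L^G}=\bigcup_x{}^x(Z_L\overline CV)$ has a centralizer in $G$ of dimension at least $\dim C_L(v)$. Let $X_{\min}$ be the open subset where equality holds. It does not depend on $P$, and $X_{\min}\cap Z_L\overline CV\subset Z_LCV$. The variety
$$\widetilde X(L,v)=G\times^{C_L^\circ(v)V}(Z_LvV\cap X_{\min})$$
is smooth and irreducible, and the map $\nu:\widetilde X(L,v)\to X_{\min}$, $[x,y]\mapsto xyx^{-1}$, is finite. By (2), the map $(x,z)\mapsto[x,zv]$ identifies
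$$G/C_L^\circ(v)\times(Z_L\cap L_{\rm gen}) \tag{3}$$
with a dense open subset. So $\widetilde X(L,v)$ is the normalization of $X_{\min}$ in the function field of (3). In particular, it is canonically independent of $P$.

Functoriality of normalization gives two kinds of maps. We write $y^n=n^{-1}yn$.

* For $n\in G$, the map $(x,z)\mapsto(xn,z^n)$ extends to a $G$-equivariant isomorphism $\rho_n:\widetilde X(L,v)\to\widetilde X(L^n,v^n)$ over $X_{\min}$. We have $\rho_{nn'}=\rho_{n'}\rho_n$. In the models given by $P$ and $P^n$, the map is $[x,y]\mapsto[xn,y^n]$.
* The map $(x,z)\mapsto(Fx,Fz)$ extends to $F:\widetilde X(L,v)\to\widetilde X(FL,Fv)$. We have $F\rho_n=\rho_{F(n)}F$. In the models given by $P$ and $F(P)$, the map is $[x,y]\mapsto[Fx,Fy]$.

If $u$ is unipotent and $\dim C_G(u)=\dim C_L(v)$, then $\Xi(u,v)=\nu^{-1}(u)$. When $L$, $u$ and $v$ are $F$-stable, this defines the action of $F$ in Theorem C.

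*Proof of Theorem C.* If $\dim L-\dim C_\iota>\dim C_G(u)$, then $u$ is outside the support of $K_L^G(\mathcal E_\iota)$. By Proposition 3.1 and triangularity, $R_L^Gf(u)=0$ for every $f$ supported on such classes $C_\iota$. This proves the first assertion.

Now assume $\dim C_G(u)=\dim C_L(v)$. Let $\mathcal E$ be the direct image of $\overline{\mathbb Q}_\ell$ under $L/C_L^\circ(v)\to C$. By Lang's theorem, $\chi_{\mathcal E}=\gamma_v/|C_L^\circ(v)^F|$. On unipotent elements, $\chi_{K_L^L(\mathcal E)}-\chi_{\mathcal E}$ is supported on $\overline C\setminus C$. The first assertion and Proposition 3.1 therefore give
$$\mathscr L(u,v)=|C_L^\circ(v)^F|\;\chi_{K_L^G(\mathcal E)}(u).$$
If $u\notin X_{\min}$, this vanishes and $\Xi(u,v)$ is empty.

By (F1), the restriction of $K_L^G(\mathcal E)$ to $X_{\min}$ is $\nu_*\overline{\mathbb Q}_\ell$. Over $\Sigma_L^G$, its Weil structure is the one defined by the action of $F$ on $\widetilde X(L,v)$. The sheaf $\nu_*\overline{\mathbb Q}_\ell$ has no non-zero local sections supported outside $\Sigma_L^G$, so the two structures agree everywhere. The trace at $u\in X_{\min}$ is thus $|\Xi(u,v)^F|$. ∎

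**Corollary 3.2.** *Let $u\in G^F$ and $v\in L^F$ be regular unipotent. If $\Xi(u,v)^F\ne\varnothing$, then ${}^*\!R_L^G\gamma_u=\gamma_v$.*

*Proof.* By Theorem C, $\mathscr L(u,\cdot)$ is supported on regular unipotent elements. The element $u$ lies in a unique conjugate of $P$, and its image in the Levi quotient is regular. So, for every regular unipotent $v'\in L$, the group $C_L(v')/C_L^\circ(v')$ acts simply transitively on $\Xi(u,v')$ through the maps $\rho_n$. Since $\Xi(u,v)$ has an $F$-fixed point $\xi$, Theorem C gives $\mathscr L(u,v)=|C_L(v)^F|$.

Suppose that $v'\in L^F$ and $\xi'\in\Xi(u,v')^F$. Choose $l\in L$ with $v^l=v'$ and $\rho_l\xi=\xi'$. Applying $F$ gives $\rho_{F(l)}\xi=\xi'$, so $F(l)l^{-1}\in C_L^\circ(v)$. By Lang's theorem, $v'$ is $L^F$-conjugate to $v$. ∎

## 4. Proof of Theorem A

It remains to find an $F$-fixed point of $\Xi(u,v)$. We do this by comparing the models of $\widetilde X$ given by two parabolic subgroups. Throughout this section, $w(J)=I$.

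### 4.1. The integers $c_i$

Define $\mathbf c:T\to T$ by $\mathbf c(t)=\prod_{\beta\in N(w)}\beta^\vee(\beta(t))$.

**Lemma 4.1.** *The number $c_i$ is a non-negative integer independent of $\alpha\in I_i$, and $\alpha(\mathbf c(t))=\alpha(t)^{c_i}$. If $\alpha\in I_i$ and $w^{-1}\alpha\in\Delta_n$, then $\alpha\in\Delta_{n+c_i}$.*

*Proof.* Write $c(w,\alpha)$ for the expression defining $c_i$. The set $N(w)$ is contained in $\Phi^+\setminus\Phi_I$ and is stable under $W_I$, so $\mathbf c$ commutes with $W_I$. The character $\alpha\circ\mathbf c=\sum_{\beta\in N(w)}\langle\alpha,\beta^\vee\rangle\beta$ is therefore negated by $s_\alpha$, and so equals $c(w,\alpha)\alpha$. The eigenspaces of $\mathbf c$ on characters are $W_I$-stable, so adjacent roots of $I$ have the same eigenvalue.

We prove integrality and the parity statement by induction on the length of $w$, for all pairs $(w,\alpha)$ such that $\alpha$ and $\alpha'=w^{-1}\alpha$ are simple. If $w\ne1$, choose $\beta\in\Delta$ with $w\beta<0$. Write $w=w_1w_2$, where $1\neq w_2\in W'=\langle s_{\alpha'},s_\beta\rangle$ and $w_1$ is minimal in $wW'$. The root $\alpha''=w_2\alpha'$ is simple, since $w_1\alpha'$ and $w_1\beta$ are positive and $w_1\alpha''$ is simple. Hence $w_2=w_0's_{\alpha'}$, where $w_0'$ is the longest element of $W'$.

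Let $|W'|=2m$. Then $N(w_2)$ consists of the positive roots of $W'$ other than $\alpha''$, so
$$c(w_2,\alpha'')=\sum_{j=1}^{m-1}2\cos^2(j\pi/m)=m-2 .$$
If $m\in\{2,4,6\}$, this is even and $\alpha''=\alpha'$. If $m=3$, it is $1$ and $\alpha''=\beta$ is adjacent to $\alpha'$. Finally, $N(w)=N(w_1)\sqcup w_1N(w_2)$ gives $c(w,\alpha)=c(w_1,\alpha)+c(w_2,\alpha'')$. ∎

### 4.2. A family through $u_\circ$

The following family is a variant of those used by Steinberg [St] and Bonnafé [B, §10]. For $I'\subset\Delta$, $n\in\mathbb Z$ and $t\in T$, put
$$X_{I',n}(t)=\prod_{\alpha\in I'\cap\Delta_n}x_\alpha(\alpha(t)^n),\qquad b_{I',n}(t)=X_{I',n}(t)\,X_{I',n+1}(t)\,t^2 .$$
We omit $I'$ when $I'=\Delta$. Then $b_0(1)=u_\circ$ and $\pi_{I'}(b_0(t))=b_{I',0}(t)$. Conjugation by $t^2$ sends $X_{I',n}(t)$ to $X_{I',n+2}(t)$, so
$$X_{I',n}(t)^{-1}\,b_{I',n}(t)\,X_{I',n}(t)=b_{I',n+1}(t). \tag{4}$$

**Lemma 4.2.** *For every $w\in W$ there is a morphism $m_w:T\to G$ such that*
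$$m_w(1)=1,\qquad m_w(t)^{-1}b_0(t)\,m_w(t)=b_0(w^{-1}t),$$
*and, whenever $\beta(t)^2\ne1$ for all roots $\beta$,*
$$m_w(t)\in U\prod_{\beta\in N(w)}\beta^\vee\!\Big(\frac{\beta(t)}{1-\beta(t)^2}\Big)\,\dot w\,U. \tag{5}$$

*Proof.* If $w=w_1w_2$ and the lengths add, we can take $m_w(t)=m_{w_1}(t)\,m_{w_2}(w_1^{-1}t)$, because $U\dot w_1U\dot w_2U=U\dot wU$. So assume $w=s_\alpha$.

Choose $n\in\{0,1\}$ with $\alpha\in\Delta_{n+1}$. Put $\theta=\alpha(t)$ and
$$M=\begin{pmatrix}\theta^n&0\\ \theta^{-1}-\theta&\theta^{-n}\end{pmatrix}.\qquad\text{Then}\qquad M^{-1}\begin{pmatrix}\theta&\theta^n\\0&\theta^{-1}\end{pmatrix}M=\begin{pmatrix}\theta^{-1}&\theta^{-n}\\0&\theta\end{pmatrix}.$$
The element $t_0=t\cdot s_\alpha(t)$ commutes with the image of $\phi_\alpha$, and
$$x_\alpha(\theta^{n+1})\,t^2=\phi_\alpha\begin{pmatrix}\theta&\theta^n\\0&\theta^{-1}\end{pmatrix}t_0 .$$
We may write this factor last in $b_n(t)$. The matrix identity shows that the map $y\mapsto\phi_\alpha(M)^{-1}y\,\phi_\alpha(M)$ sends it to the corresponding factor of $b_n(s_\alpha t)$.

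Since $\phi_\alpha(M)\in U_{-\alpha}\,\alpha^\vee(\theta^n)$, the same map sends $x_\beta(a)$ to $x_\beta(a\theta^{-n\langle\beta,\alpha^\vee\rangle})$ for every simple root $\beta\neq\alpha$. For $\beta\in\Delta_n$, this changes $\beta(t)^n$ into $\beta(s_\alpha t)^n$. For $\beta\in\Delta_{n+1}\setminus\{\alpha\}$ it changes nothing, and $\beta(s_\alpha t)=\beta(t)$. Hence
$$\phi_\alpha(M)^{-1}b_n(t)\,\phi_\alpha(M)=b_n(s_\alpha t).$$

Take $m_{s_\alpha}(t)=\phi_\alpha(M)$ if $n=0$. If $n=1$, take $m_{s_\alpha}(t)=u_{\Delta,0}\,\phi_\alpha(M)\,u_{\Delta,0}^{-1}$ and use (4). In both cases $m_{s_\alpha}(1)=1$, and (5) is read off from the lower left entry of $M$. ∎

### 4.3. Comparing the two models

Let $u\in\mathcal U$, $v_I=\pi_I(u)$ and $v_J=\pi_J(u)$. Write $[x,y]_I$ for points of $\widetilde X(L_I,v_I)$ in the model given by $P_I$, and similarly for $J$.

**Proposition 4.3.** *The element $\tilde w$ of (1) satisfies $\tilde wv_J\tilde w^{-1}=v_I$ and $\rho_{\tilde w}[1,u]_I=[1,u]_J$.*

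*Proof.* If $u=xu_\circ x^{-1}$ with $x\in U$, then $\rho_{\pi_I(x)}[1,u]_I=[x,u_\circ]_I$, and likewise for $J$. By $G$-equivariance we may thus assume $u=u_\circ$ and $\tilde w=\kappa_w\dot w$.

*Step 1: a first conjugating element.* Put
$$\kappa(t)=\prod_iX_{I_i,0}(t)\cdots X_{I_i,c_i-1}(t),\qquad n_1(t)=\kappa(t)\,\mathbf c(t)\,\dot w .$$
The Tits lift $\dot w$ preserves the pinnings. So, by Lemma 4.1, conjugation by $\mathbf c(t)\dot w$ sends $b_{J,0}(w^{-1}t)$ to $\prod_i\big(X_{I_i,c_i}(t)X_{I_i,c_i+1}(t)\big)\,t^2$. Applying (4) in each component gives
$$n_1(t)\,b_{J,0}(w^{-1}t)\,n_1(t)^{-1}=b_{I,0}(t). \tag{6}$$
At $t=1$ this is the first assertion. For $z\in Z_{L_I}$ we have $\kappa(z)=\kappa_w$ and $\mathbf c(z)\in Z_{L_I}$, so $n_1(z)\in Z_{L_I}\tilde w$.

*Step 2: a second conjugating element.* Let $T'$ be the set of $t\in T$ with $\beta(t)^2\ne1$ for all $\beta\in\Phi\setminus\Phi_I$. By (2), there are morphisms $y_I:T'\to V_I$ and $y_J:T'\to V_J$ with
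$$b_0(t)={}^{y_I(t)}b_{I,0}(t),\qquad b_0(w^{-1}t)={}^{y_J(t)}b_{J,0}(w^{-1}t).$$
By Lemma 4.2, $n_2(t)=y_I(t)^{-1}m_w(t)\,y_J(t)$ also satisfies (6). So $j(t)=n_2(t)\,n_1(t)^{-1}$ defines a morphism $T'\to G$, and $j(t)$ centralizes $b_{I,0}(t)$.

Let $T''$ be the set of $t\in T$ with $\alpha(t)^2\neq1$ for all $\alpha\in\Phi_I$. By (2) applied to $T\subset L_I$, there is a unique morphism $y:T''\to U_I$ with $b_{I,0}(t)={}^{y(t)}t^2$. It is invariant under translation by $Z_{L_I}$.

For general $t$ we have $C_G(t^2)=T$, so $j(t)={}^{y(t)}t'$ for some $t'\in T$. Then $n_2(t)=j(t)n_1(t)$ lies in $Ut'\mathbf c(t)\dot w$. It also lies in the double coset (5). Uniqueness in the Bruhat decomposition determines $t'$, and we obtain, for general $t$,
$$j(t)=y(t)\Big(\prod_{\beta\in N(w)}\beta^\vee\big(1-\beta(t)^2\big)^{-1}\Big)y(t)^{-1}. \tag{7}$$

*Step 3: connecting $j$ to the identity.* Choose a cocharacter $\varepsilon\mapsto z_\varepsilon$ of $Z_{L_I}$ such that $\beta(z_\varepsilon)=\varepsilon^{a_\beta}$ with $a_\beta>0$ for all $\beta\in\Phi^+\setminus\Phi_I$. Let
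$$\mathcal T=\{(t,\varepsilon)\in T\times\mathbb A^1:\ \varepsilon^{2a_\beta}\beta(t)^2\ne1\text{ for all }\beta\in\Phi^+\setminus\Phi_I\}.$$
The map $\tilde\jmath(t,\varepsilon)=j(tz_\varepsilon)$ is a morphism on the part of $\mathcal T$ where $\varepsilon\ne0$. By (7), it agrees generically with
$$y(t)\Big(\prod_{\beta\in N(w)}\beta^\vee\big(1-\varepsilon^{2a_\beta}\beta(t)^2\big)^{-1}\Big)y(t)^{-1},$$
which is a morphism on the part where $t\in T''$.

These two open sets cover the smooth variety $\mathcal T$ outside a closed subset of codimension at least two. As $G$ is affine, $\tilde\jmath$ extends to all of $\mathcal T$. By density, it takes values in $L_I$ and satisfies $\tilde\jmath(t,0)=1$ for all $t$.

For $\varepsilon\neq0$, the element $\tilde\jmath(1,\varepsilon)$ centralizes $b_{I,0}(z_\varepsilon)=v_Iz_\varepsilon^2$. So $\varepsilon\mapsto\tilde\jmath(1,\varepsilon)$ is a connected curve in $C_{L_I}(v_I)$ passing through $1$. Thus $j(z_\varepsilon)\in C_{L_I}^\circ(v_I)$ whenever $z_\varepsilon\in T'$. With Step 1 this gives
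$$n_2(z_\varepsilon)\in C_{L_I}^\circ(v_I)\,\tilde w=\tilde w\,C_{L_J}^\circ(v_J). \tag{8}$$

*Step 4: specializing to $\varepsilon=1$.* Let $z=z_\varepsilon\in T'$ and $z'=w^{-1}z$. The point $[1,b_0(z)]_I=[y_I(z),z^2v_I]_I$ lies in the open set (3), where $\rho_{\tilde w}$ is given by its defining formula. Using (8), we get
$$\rho_{\tilde w}[1,b_0(z)]_I=[y_I(z)n_2(z),\,z'^2v_J]_J=[m_w(z)y_J(z),\,z'^2v_J]_J=[m_w(z),\,b_0(z')]_J .$$
The first and last terms are morphisms in $\varepsilon$ near $\varepsilon=1$, because $b_0(1)=u_\circ$ is regular. At $\varepsilon=1$ we obtain $\rho_{\tilde w}[1,u_\circ]_I=[1,u_\circ]_J$. ∎

*Proof of Theorem A.* Since $F(L_I)=L_J$ and $F(v_I)=v_J$, the first assertion of Proposition 4.3 shows that $L$ and $v$ are $F$-stable. Put $\xi=\rho_g^{-1}[1,u]_I\in\Xi(u,v)$. Using $F(P_I)=P_J$ and $F(g)=g\tilde w$, we find
$$\rho_{F(g)}F(\xi)=F([1,u]_I)=[1,u]_J=\rho_{\tilde w}\rho_g\xi=\rho_{F(g)}\xi .$$
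So $F(\xi)=\xi$, and Corollary 3.2 applies. ∎

### 4.4. Two examples

Taking $I=J$ in Proposition 4.3 determines Bonnafé's stabilizer $H_G(L_I,v_I,1)$ for every $I$ and every $p$. It consists of the classes of the elements $\tilde w$ with $w(I)=I$.

*(a)* Let $G=\mathrm{SL}_{2n}$, let $I$ be of type $A_{n-1}\times A_{n-1}$, and let $u$ be a Jordan block. The Tits lift of the block transposition is $\left(\begin{smallmatrix}0&(-1)^n\\1&0\end{smallmatrix}\right)$, written in $n\times n$ blocks. On the other hand, $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ lies in $C_G^\circ(v_I)$. The ratio $(-1)^{n-1}$ is the value found in [B, §13].

*(b)* Let $G=\mathrm{Sp}_6$ with $p=2$, let $I$ be of type $C_2$, and take $u=u_\circ$ and $w\neq 1$. Here $c_1=2$, so $\kappa_w=v_I$, which does not lie in $C_{L_I}^\circ(v_I)$. Although $v_I$ is fixed by $\mathrm{ad}(\dot w)\circ F$, the class in Theorem A is the *other* regular unipotent class of $L_I^{\dot wF}$.

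## 5. Gelfand–Graev characters

In this section $L={}^gL_I$ with $g^{-1}F(g)=\dot w$, and $L$ carries the induced pinning. Let $\bar\gamma^G$ be the average of the $\gamma_u$ over $u\in\mathcal U^F$, and define $\bar\gamma^L$ in the same way.

**Lemma 5.1.** ${}^*\!R_L^G\bar\gamma^G=\bar\gamma^L$.

*Proof.* Fix $u\in\mathcal U^F$ and put $A=C_U(u)/C_U^\circ(u)$. For $a\in C_U(u)$, choose $h\in U$ with $h^{-1}F(h)=a$ and put $u_a={}^hu$. The $U^F$-classes in $\mathcal U^F$ correspond to the $F$-conjugacy classes of $A$. Their sizes are proportional to the sizes of those classes, since $|C_U^\circ(u_a)^F|=q^{|\Delta|}$ for all $a$. So $\bar\gamma^G$ is the average of the $\gamma_{u_a}$ over $a\in A$. The same holds in $L$.

By Lang's theorem, choose $g_1\in gU_I$ with $g_1^{-1}F(g_1)=\tilde w$, and put $v={}^{g_1}\pi_I(u)\in\mathcal U_L^F$. Consider the homomorphism
$$\vartheta:C_U(u)\to C_{U_L}(v),\qquad a\mapsto{}^{F(g_1)}\pi_J(a).$$
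It is surjective on component groups. Indeed, $C_{U_J}(v_J)V_J$ acts transitively on the connected variety $\mathcal U\cap v_JV_J$, and the stabilizer of $u$ is $C_U(u)$.

Given $a$ and $h$, choose $h'\in U_L$ with $h'^{-1}F(h')=\vartheta(a)$, and put $g_2=h'g_1\pi_I(h)^{-1}$. Then $g_2^{-1}F(g_2)=\pi_I(h)\,\tilde w\,\pi_J(h)^{-1}$, which is the element (1) for $u_a$. Moreover, ${}^{g_2}L_I=L$ and ${}^{g_2}\pi_I(u_a)={}^{h'}v=v_{\vartheta(a)}$. Theorem A gives ${}^*\!R_L^G\gamma_{u_a}=\gamma_{v_{\vartheta(a)}}$. Now average over $A$. ∎

**Proposition 5.2.** ${}^*\!R_L^G\Gamma_\psi=\pm\Gamma_{\psi_L}$.

*Proof.* Following [DLM1, DLM2], we apply Alvis–Curtis duality $D$ and compare Gauss sums. It suffices to prove that ${}^*\!R_L^GD_G\Gamma_\psi=D_L\Gamma_{\psi_L}$.

*Step 1: a formula for $D_G\Gamma_\psi$.* For a $\sigma$-orbit $\omega\subset\Delta$, put $\psi_\omega(u)=\psi_0(\sum_{\alpha\in\omega}u_\alpha)$. By Rodier's theorem [DLM1, Theorem 2.9], the Harish-Chandra restriction of $\Gamma_\psi$ to an $F$-stable standard Levi subgroup $L_{I'}$ is induced from the restriction of $\psi$ to $U_{I'}^F$. The definition of $D_G$ then gives
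$$D_G\Gamma_\psi=\mathrm{Ind}_{U^F}^{G^F}\prod_\omega(1-\psi_\omega)=\frac1{|U^F|}\sum_{u\in U^F}\prod_\omega\big(1-\psi_\omega(u)\big)\,\gamma_u .$$
Only those $u$ whose simple coordinates are all non-zero contribute.

Let $H_G=Z(G)/\{z^{-1}F(z):z\in Z(G)\}$. For $z\in Z(G)$, conjugation by any $h\in G$ with $h^{-1}F(h)=z$ defines an operator $f\mapsto{}^zf$ on class functions of $G^F$. It depends only on the image of $z$ in $H_G$. Choosing $h$ in $L$ shows that ${}^*\!R_L^G({}^zf)={}^z({}^*\!R_L^Gf)$.

Let $S=\{s\in(k^\times)^\Delta:s_{\sigma\alpha}=s_\alpha^q\}$. For $s\in S$, choose $t\in T$ with $\alpha(t)=s_\alpha$ for all $\alpha\in\Delta$, and let $\partial s\in H_G$ be the class of $t^{-1}F(t)$. The elements of $U^F$ with simple coordinates $s$ form the set ${}^t(\mathcal U^F)$. Hence
$$D_G\Gamma_\psi=\sum_{z\in H_G}\mu_G(z)\,{}^z\bar\gamma^G,\qquad \mu_G(z)=q^{-|\Delta|}\sum_{\partial s=z}\ \prod_\omega\Big(1-\psi_0\Big(\sum_{\alpha\in\omega}s_\alpha\Big)\Big).$$
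The same formula holds for $L$. By Lemma 5.1, it remains to show that $\mu_L$ is the push-forward of $\mu_G$ under $H_G\to H_L$. By Fourier inversion, this amounts to
$$\sum_{z\in H_G}\mu_G(z)\zeta(z)=\sum_{z\in H_L}\mu_L(z)\zeta(z)\quad\text{for every character $\zeta$ of }H_L. \tag{9}$$

*Step 2: proof of (9).* Identify $(L,F)$ with $(L_I,\mathrm{ad}(\dot w)\circ F)$, and fix an embedding $\iota:k^\times\to\overline{\mathbb Q}_\ell^\times$. View $\zeta$ as a character of $Z(L_I)$. It is trivial on the identity component, so $\zeta=\iota\circ\lambda$ for a character $\lambda$ of $T$ of the form
$$\lambda=\sum_{\alpha\in I}\lambda_\alpha\alpha,\qquad\lambda_\alpha\in\mathbb Z_{(p)} .$$
Put $\lambda_\alpha=0$ for $\alpha\in\Delta\setminus I$. The character $\lambda\circ F-\lambda=\sum_\alpha(q\lambda_{\sigma\alpha}-\lambda_\alpha)\alpha$ is trivial on $Z(G)$. So its coefficients lie in $\mathbb Z[1/p]\cap\mathbb Z_{(p)}=\mathbb Z$, and
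$$\zeta(\partial s)=\iota\Big(\prod_\alpha s_\alpha^{\,q\lambda_{\sigma\alpha}-\lambda_\alpha}\Big).$$
On an orbit $\omega\ni\alpha$ of size $e$ we have $s_{\sigma^i\alpha}=x^{q^i}$ with $x\in\mathbb F_{q^e}^\times$, and the product over $\omega$ telescopes to $x^{(q^e-1)\lambda_\alpha}$. So the left side of (9) is the product over all orbits of the numbers $E(e,\lambda_\alpha)$, where
$$E(e,a)=q^{-e}\sum_{x\in\mathbb F_{q^e}^\times}\big(1-\psi_0(\mathrm{Tr}_{\mathbb F_{q^e}/\mathbb F_q}x)\big)\,\iota\big(x^{(q^e-1)a}\big).$$

If $a\in\mathbb Z$, then $E(e,a)=1$. Otherwise $E(e,a)$ is $-q^{-e}$ times a Gauss sum. Let $o$ be the orbit of $a$ in $\mathbb Z_{(p)}/\mathbb Z$ under multiplication by $q$. Then $|o|$ divides $e$, and $E_o=E(|o|,a)$ depends only on $o$. The Hasse–Davenport relation gives $E(e,a)=E_o^{\,e/|o|}$. All the $\lambda_\alpha$ with $\alpha\in\omega$ lie in the same orbit $o$. The left side of (9) is therefore
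$$\prod_{o\ne\{0\}}E_o^{\,n_o/|o|},\qquad n_o=\#\{\alpha\in I:\ \lambda_\alpha\bmod\mathbb Z\in o\}.$$
This expression does not involve the permutation $\sigma$. The same calculation in $L_I$, with $w\sigma$ in place of $\sigma$, gives the same value for the right side of (9). ∎

## 6. Proof of Theorem B

The remaining ingredient is a vanishing theorem. Its proof is independent of §§2–5. It combines Artin vanishing with Rodier's principle that only the open Bruhat cell supports a regular character. This combination is familiar from the geometric Whittaker model [BBM]. For Borel subgroups the result is due to Dudas [Du].

Let $\Bbbk$ be the residue field of $\mathcal O$.

**Proposition 6.1.** $e_\psi H_c^i(Y,\Bbbk)=0$ *for $i\neq d$.*

*Proof.* The set $VF(V)$ is closed in $G$, being an orbit of the unipotent group $V\times F(V)$. So $Y$ is closed in $G/V$. Since $G/V\to G/P$ is an $L$-torsor, the map $f:Y\to G/P$ is affine. It is also quasi-finite, because its non-empty fibres are $L^F$-orbits. By [BBD, 4.1.3], both $Rf_!\Bbbk[d]$ and $Rf_*\Bbbk[d]$ are perverse.

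*Step 1: descent along the Lang map.* Consider the smooth maps
$$a:G\to G/P,\quad x\mapsto xP,\qquad\qquad b:G\to V\backslash G,\quad x\mapsto Vx^{-1}F(x),$$
and the projection
$$f':\{(Vh,l)\in V\backslash G\times L:\ h\in V\,lF(l)^{-1}F(V)\}\longrightarrow V\backslash G .$$
The pull-back of $f$ along $a$ and the pull-back of $f'$ along $b$ are both the projection $\{(x,l)\in G\times L:xlV\in Y\}\to G$.

Let $\mathcal F$ be a cohomology sheaf of $Rf_!\Bbbk$ or of $Rf_*\Bbbk$. By proper or smooth base change, $a^*\mathcal F\simeq b^*\mathcal G$ for a sheaf $\mathcal G$ on $V\backslash G$. This isomorphism is $G^F$-equivariant, where the action on $b^*\mathcal G$ comes from the $G^F$-invariance of $b$.

*Step 2: $e_\psi H_c^*(O,\mathcal F)=0$ for every $U$-orbit $O\subset G/P$ that is not open.* Write $O=UnP/P$ with $T\subset{}^nP$. There is a simple root $\alpha$ with $U_\alpha\subset{}^nV$. Otherwise the parabolic subgroup opposite to ${}^nP$ with respect to $T$ would contain $B$, and $O$ would be open.

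The map $U\to O$, $y\mapsto ynP$, is a $U^F$-equivariant bundle of affine spaces. So it suffices to prove the vanishing for the pull-back of $\mathcal F$ to $U$. By Step 1 this pull-back is $\mathrm{La}^*\mathcal M$, where $\mathrm{La}(y)=y^{-1}F(y)$ and $\mathcal M$ is the pull-back of $\mathcal G$ under $y\mapsto Vn^{-1}yF(n)$. This last map factors through $U_\alpha\backslash U$. By the projection formula,
$$e_\psi H_c^*(U,\mathrm{La}^*\mathcal M)=H_c^*(U,\mathcal M\otimes e_\psi\mathrm{La}_*\Bbbk).$$

The sheaf $e_\psi\mathrm{La}_*\Bbbk$ is the pull-back of a non-trivial Artin–Schreier sheaf under the homomorphism $U\to\mathbb G_a$, $y\mapsto\sum_{\beta\in\Delta}y_\beta$. This homomorphism maps each coset $U_\alpha y$ isomorphically onto $\mathbb G_a$, and $\mathcal M$ is constant on that coset. A non-trivial Artin–Schreier sheaf on $\mathbb G_a$ has no compactly supported cohomology. So the direct image with compact supports of $\mathcal M\otimes e_\psi\mathrm{La}_*\Bbbk$ on $U_\alpha\backslash U$ is zero, which proves the claim.

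*Step 3.* Let $\Omega$ be the open $U$-orbit, and let $\mathcal K$ be $Rf_!\Bbbk$ or $Rf_*\Bbbk$. Multiplication by $e_\psi$ is exact, so Step 2 gives
$$e_\psi H^i(G/P,\mathcal K)=e_\psi H_c^i(\Omega,\mathcal K).$$
Since $\Omega$ is affine and $\mathcal K[d]$ is perverse, the right side vanishes for $i<d$ [BBD, 4.1.2]. Thus
$$e_\psi H_c^i(Y,\Bbbk)=0=e_\psi H^i(Y,\Bbbk)\qquad\text{for }i<d .$$
The same holds for $\psi^{-1}$. By Poincaré duality, $e_\psi H_c^i(Y,\Bbbk)$ is dual to $e_{\psi^{-1}}H^{2d-i}(Y,\Bbbk)$, so it also vanishes for $i>d$. ∎

*Proof of Theorem B.* The group $L^F$ acts freely on $Y$, so $R\Gamma_c(Y,\mathcal O)$ is a perfect complex of $\mathcal OL^F$-modules [DL, §3]. So is its direct summand $e_\psi R\Gamma_c(Y,\mathcal O)$. By Proposition 6.1, the derived reduction of this summand to $\Bbbk$ is concentrated in degree $d$. The summand is therefore $Q[-d]$, for a module $Q$ that is free over $\mathcal O$ and has finite projective dimension over $\mathcal OL^F$. Such a module is projective.

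The trace of right multiplication by $l\in L^F$ on $Q$ is
$$\frac{(-1)^d}{|U^F|}\sum_{u\in U^F}\psi(u)^{-1}\mathscr L(u,l^{-1})=(-1)^d\,{}^*\!R_L^G\Gamma_\psi(l),$$
where we used $\mathscr L(u^{-1},l^{-1})=\mathscr L(u,l)$. By Proposition 5.2 this character is $\pm\Gamma_{\psi_L}$, and evaluation at $l=1$ shows that the sign is $+$. So the projective modules $Q$ and $e_{\psi_L}\mathcal OL^F$ have the same character, and hence they are isomorphic. ∎

*Proof of the Corollary.* Part (a) follows by tensoring with $M$. Part (b) follows from [BK, Theorem 2.7(a)], which deduces the integrality of the Curtis homomorphism from the isomorphism of Theorem B. The choice of Gelfand–Graev module of $L^F$ does not matter here: diagonal automorphisms permute these modules transitively and fix each rational Lusztig series. ∎
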